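# Non-uniqueness of finite-energy solutions of the Landau–Lifshitz equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the undamped Landau–Lifshitz equation is not uniquely solvable in the energy space in dimension $d\ge3$. We construct two solutions with the same small initial datum. Both are Hölder continuous, conserve the energy, are classical for positive times, and are limits of smooth solutions. Non-uniqueness holds in $H^s$ for every $s<d/2$ and $d\ge2$. The proof uses a phase–amplitude reformulation with estimates uniform in the semiclassical parameter, along a sequence of scales on which this parameter tends to zero.

## 1. Introduction

This article deals with weak solutions $\mathbf m:[0,T]\times\mathbb R^d\to\mathbb S^2$, $d\ge 2$, of the Landau–Lifshitz equation without damping, also called the Schrödinger map equation,
$$\partial_t\mathbf m=\tfrac12\,\mathbf m\times\Delta\mathbf m=\tfrac12\sum_k\partial_k(\mathbf m\times\partial_k\mathbf m).\tag{1.1}$$
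A weak solution is a map in $C([0,T];L^2_{loc})$, with $\nabla\mathbf m\in L^1_{loc}([0,T]\times\mathbb R^d)$, which satisfies the divergence form of (1.1) in distributions. We take $\mathbf n=(0,0,1)$ as the value at infinity.

Smooth solutions conserve the energy $\frac12\int|\nabla\mathbf m|^2$. The scale-invariant Sobolev space is $\dot H^{d/2}$, so the energy is supercritical for $d\ge3$.

### 1.1. Motivation

Sulem, Sulem and Bardos [20] proved in 1986 that every finite-energy datum generates a global weak solution. To our knowledge, the uniqueness of these solutions for $d\ge3$ has remained undecided. Uniqueness is known for more regular solutions [20, 18], and in dimension one there is a weak–strong stability estimate [15]. For small data in the critical space, the smooth flow extends continuously [3].

Non-uniqueness is known for neighbouring equations: the harmonic map heat flow [12, 13], the Landau–Lifshitz equation with positive Gilbert damping [2], and wave maps in dimension three [21]. These examples start from discontinuous data, such as singular harmonic maps.

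One may therefore hope that, for (1.1), uniqueness follows from continuity, from energy conservation, or from being a limit of smooth solutions. Our aim is to show that these properties do not suffice, even all together.

### 1.2. Reformulation of the problem

In the stereographic coordinate $z=(m_1+im_2)/(1+m_3)$, equation (1.1) reads
$$i\partial_tz+\tfrac12\Delta z=F(z):=g(z)\,(\nabla z)^2,\qquad g(z)=\frac{\bar z}{1+|z|^2},\tag{1.2}$$
where $\xi^2=\xi\cdot\xi$ and the dot product is bilinear. Let $\Theta>0$ and $z(t,x)=\sqrt{\Theta\varepsilon}\,u(t/T,x/L)$ with $\varepsilon=T/L^2$. Then
$$i\partial_tu+\frac\varepsilon2\Delta u=\Theta\,\frac{\bar u\,(\varepsilon\nabla u)^2}{1+\Theta\varepsilon|u|^2}.\tag{1.3}$$
If $u=Ae^{iS/\varepsilon}$ and $\partial_tS+\frac12|\nabla S|^2=0$, this becomes
$$i\Big(\partial_t+\nabla S\cdot\nabla+\frac{\Delta S}2\Big)A+\frac\varepsilon2\Delta A=\Theta\,\frac{\bar A\,(iA\nabla S+\varepsilon\nabla A)^2}{1+\Theta\varepsilon|A|^2}.\tag{1.4}$$

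In (1.4), $\varepsilon$ is no longer a singular parameter. This is the principle on which Chartier, Le Treust and Méhats [7], following [14, 4], build uniformly accurate splitting schemes.

We put it to another use. We choose scales $T_n,L_n\to0$ for which $\varepsilon_n=T_n/L_n^2$ tends to zero geometrically. The limit $t\to0$ then becomes a semiclassical limit, and one expansion, uniform in $\varepsilon$, describes all the scales. Our phases have no caustics for $t\ge0$, so the viscosity added in [4, 7] is not needed.

### 1.3. Construction of the solutions

At each scale the initial datum contains three narrow diverging beams: a carrier and two pumps. They cross once, together with the carrier of the next smaller scale, and the four velocities form a rectangle. The profile $B$ of the incoming carrier determines that of the outgoing one through the composition of two flows.

*First flow.* During the crossing, the resonant interaction changes the intensity of the outgoing carrier by a small amount proportional to $\operatorname{Im}B$.

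*Second flow.* The carrier then travels alone, and self-phase modulation turns this small change into a phase of order one.

We tune the parameters so that the composition is close to $B\mapsto\exp(\frac{i\pi}2\operatorname{Im}B)$. This map has two attracting states, $\pm i$. Either one can be passed up from infinitely small scales, and the initial datum does not determine which.

### 1.4. Main result

Let $X=H^s(\mathbb R^d)\cap C^\alpha(\mathbb R^d)$, where $C^\alpha$ denotes the bounded Hölder continuous functions.

**Theorem 1.1.** *Let $d\ge2$, $0<\alpha<\frac12$, $0\le s<\frac d2-(d-1)\alpha$ and $\eta>0$. There is a map $\mathbf m_0:\mathbb R^d\to\mathbb S^2$, smooth outside the origin and equal to $\mathbf n$ outside the unit ball, and there are two weak solutions $\mathbf m^\pm$ of (1.1) on $[0,1]$ with $\mathbf m^\pm(0)=\mathbf m_0$, such that:*

*(i) $\mathbf m^\pm-\mathbf n\in C([0,1];X)$, with norm at most $\eta$.*

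*(ii) $\mathbf m^\pm$ are classical solutions for $t>0$, and $\|\nabla\mathbf m^\pm(t)\|_{L^\infty}\le Ct^{-1/2}$.*

*(iii) There are times $t_N\to0$ and solutions $\mathbf m^{\pm,N}\in\mathbf n+C([t_N,1];H^\infty)$ such that $\sup_{[t_N,1]}\|\mathbf m^{\pm,N}-\mathbf m^\pm\|_X\to0$.*

*(iv) $\mathbf m^+(t)\neq\mathbf m^-(t)$ along a sequence of times tending to $0$.*

*If $s\ge1$, both solutions conserve the energy.*

**Remark 1.2.** For $d\ge3$, the value $s=1$ is allowed whenever $\alpha<\frac{d-2}{2(d-1)}$. Finite-energy solutions are thus not unique. They can be continued for $t\ge1$ as weak solutions by [20].

**Remark 1.3.** Every $s<d/2$ is allowed if $\alpha$ is small. This range is optimal: by [3], properties (i), (iii) and (iv) cannot hold together for $s=d/2$ and small $\eta$.

**Remark 1.4.** We make no claim about smooth initial data, about finite-energy solutions in dimension two, or about positive damping.

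Several ingredients of the proof have precedents.

- Non-uniqueness by a cascade from infinite frequency appears in [8, 10], and non-uniqueness by instability in similarity variables in [16, 1].
- The expansions belong to multiphase weakly nonlinear geometric optics [17, 5], and resonant rectangles are central in [11].
- Amplification by a nonlinear phase is the instability mechanism of [9], and disjoint bubbles at all scales are used in [6].
- The final compactness argument is of the type introduced in [19].

In Section 2 we state four lemmas and deduce Theorem 1.1 from them. Three of them are proved in Section 3. The remaining one, which is geometric, is proved in the appendix.

## 2. Preparatory results and proof of Theorem 1.1

### 2.1. Notations

Taking $\lambda$ slightly smaller than $1-2\alpha$, we fix $\lambda\in(0,1)$ such that
$$\alpha<\tfrac12(1-\lambda),\qquad s<\tfrac12\big(1+(d-1)\lambda\big).\tag{2.1}$$
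For small $\kappa>0$, set
$$\mu=\kappa^\lambda,\qquad \nu=\kappa\mu,\qquad \theta=\kappa/\mu=\nu/\mu^2.$$
Scale number $n$ has length $\mu^n$, time $\nu^n$ and semiclassical parameter $\varepsilon_n=\theta^n$.

Fix a smooth radial function $0\le\rho\le1$, supported in the unit ball and equal to $1$ for $|y|\le\frac12$. Let $k_0=\int_{\mathbb R}\rho(\tau,0,\dots,0)^2d\tau$. For large $\Theta$, set
$$G=\frac{\pi(d-1)}{32k_0},\qquad \varsigma=\theta^{1/2}\Big(\frac{2\nu}{1+\nu}\Big)^{d/2},\qquad \delta=\frac{G}{\kappa^3\varsigma\,\Theta^2},\qquad \chi=\Theta\delta.$$
Note that $\varsigma\le2^{d/2}\kappa$. We first choose $\kappa$ small and then $\Theta$ large. The symbols $C_\kappa$ and $O_\kappa$ allow dependence on $\kappa$ but not on $\Theta$. In particular $\chi=O_\kappa(1/\Theta)$.

**Phases.** We identify the $(x_1,x_2)$-plane with $\mathbb C$. Let $\mathbf e=1+i$, and let $\omega$ be the rotation of this plane by $2\pi/3$, acting trivially on the other coordinates. Define
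$$V_1=\frac{(1-\mu\omega)\mathbf e}{1-\nu},\qquad V_0=\kappa\omega^{-1}V_1,$$
and, for $a\in\{0,1\}$,
$$\ell_a(t)=\mathbf e+(t-1)V_a,\qquad S_a=\frac{|x-\ell_a(-\nu^a)|^2}{2(t+\nu^a)},$$
$$D_a(t)=\frac{t+\nu^a}{2\kappa^a},\qquad y_a=\frac{x-\ell_a(t)}{\delta D_a(t)}.$$
The phase $S_a$ solves the eikonal equation for $t\ge0$, and $y_a$ is constant along its rays. With $(\tilde t,\tilde x)=(t/\nu,\omega^{-1}x/\mu)$, we have
$$\ell_1(t)=\mu\omega\,\ell_0(\tilde t),\qquad S_1(t,x)=\theta^{-1}S_0(\tilde t,\tilde x),\qquad y_1(t,x)=\omega\,y_0(\tilde t,\tilde x).\tag{2.2}$$

Split $x=(x',x'')\in\mathbb R\times\mathbb R^{d-1}$. Then $S_a=S_a'(t,x')+S_a''(t,x'')$, and each term solves the eikonal equation. For $j\in\mathbb Z^2$, let
$$S_j=S_0+j_1(S_1'-S_0')+j_2(S_1''-S_0''),\qquad v_j=\nabla S_j,$$
$$\mathcal L_j=\partial_t+v_j\cdot\nabla+\tfrac12\Delta S_j.$$
A direct computation gives
$$q_j:=\partial_tS_j+\tfrac12|v_j|^2=\tfrac{j_1(j_1-1)}2|\nabla'(S_1-S_0)|^2+\tfrac{j_2(j_2-1)}2|\nabla''(S_1-S_0)|^2.\tag{2.3}$$
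Thus $q_j=0$ on $\square=\{00,10,01,11\}$. The index $00$ is the outgoing carrier, $11$ is the incoming carrier, and $10,01$ are the pumps. For $j\in\square$ we set $\ell_j=(\ell'_{j_1},\ell''_{j_2})$ and $V_j=(V'_{j_1},V''_{j_2})$.

**Supports.** For $a\in\{0,1\}$, let $\mathcal B'_a(t)=\{x':|y_a'|\le2+a\}$. For other integers $a$, let $\mathcal B'_a=\mathcal B'_0\cap\mathcal B'_1$. Define $\mathcal B''_a$ in the same way, and put $\mathcal B_j=\mathcal B'_{j_1}\times\mathcal B''_{j_2}$. For $j\in\square$, the rays of $S_j$ preserve $\mathcal B_j$.

At scale $n\ge0$ we use the lines $\ell_j^n(t)=(\mu\omega)^n\ell_j(t/\nu^n)$. By (2.2), $\ell_{11}^n=\ell_{00}^{n+1}$. For $j\in\{00,10,01\}$, the *tube* around $\ell_j^n$ is
$$\big\{t\ge0,\ |x-\ell_j^n(t)|\le3\delta\nu^{-1}(\mu^n+\kappa^{-n}t)\big\}.$$
For each $j\in\square$, the set $\mathcal B_j$ rescaled to scale $n$ lies in the tube around $\ell_j^n$.

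**Norms.** With $r=d+8$ and $0<t\le1$, we write
$$\|w\|_t=\sum_{l+|\gamma|\le r}\|\langle x\rangle^l(t\partial_x)^\gamma w\|_{L^2}.$$

### 2.2. Local existence

We use the following classical result [20, 18].

**Theorem 2.1.** *If $\mathbf m_0-\mathbf n\in H^\infty$, equation (1.1) has a unique maximal solution in $\mathbf n+C([0,T^*);H^\infty)$. It conserves the energy. If $T^*<\infty$, then $\|\mathbf m(t)-\mathbf n\|_{H^r}$ is unbounded as $t\to T^*$.*

### 2.3. The main lemmas

**Lemma 2.2.** *For $\kappa$ small there is $\Lambda=\Lambda(\kappa)$ such that the following holds for $\Theta$ large. The tubes are pairwise disjoint, except that the four tubes around $\ell^n_j$, $j\in\square$, may meet when $|t/\nu^n-1|<\Lambda\delta$. Moreover, $\mathcal B_0'\cap\mathcal B_1'$ and $\mathcal B_0''\cap\mathcal B_1''$ are empty when $|t-1|\ge\Lambda\delta$.*

We set
$$t^\pm=1\pm\Lambda\delta,\qquad t_n=\nu^nt^-,\qquad I=\int_{t^+}^{t^-/\nu}D_0^{-d}\,dt,\qquad \varphi=\Theta I|V_0|^2.$$

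We now define the transfer map. Let $\mathcal F$ be the space of smooth functions supported in $\{|y|\le3\}$, and let $B\in\mathcal F$ with $|B|\le2$. On $[t^-,t^+]$, solve
$$\mathcal L_jA_j=i\Theta N_j(A),\qquad j\in\square,\tag{2.4}$$
where
$$N_j(A)=\sum_{\substack{j^1-j^2+j^3=j\\ j^1,j^2,j^3\in\square}}(v_{j^1}\cdot v_{j^3})\,A_{j^1}\bar A_{j^2}A_{j^3}.$$
With $(\sigma_{00},\sigma_{10},\sigma_{01})=(e^{-i\varphi},-e^{-i\varphi},1)$, the data are
$$A_j(t^-)=\sigma_j\,\rho\Big(\frac{x-\ell_j(t^-)}\delta\Big),\qquad j\ne11,\tag{2.5}$$
$$A_{11}(t^-)=\theta^{1/2}D_0(t^-/\nu)^{-d/2}B(\omega^{-1}y_1).\tag{2.6}$$
Write $A_{00}(t^+)=D_0(t^+)^{-d/2}b(y_0)$ and set
$$\mathcal TB(y)=b(y)\exp\big(i\Theta I\,|V_0+\tfrac\delta2y|^2\,|b(y)|^2\big).\tag{2.7}$$
We denote by $\mathcal T'(B)$ the real-linear map obtained by linearizing (2.4)–(2.7).

**Lemma 2.3.** *For $\kappa$ small and $\Theta$ large, $\mathcal T$ is well defined and has two fixed points $B_0^\pm\in\mathcal F$ with $\pm\operatorname{Im}B_0^\pm(0)\ge0.9$. For all $k\ge1$ and $f\in\mathcal F$, the equation*
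$$B=\theta^k\mathcal T'(B_0^\pm)B+f$$
*has a solution in $\mathcal F$.*

From now on $\kappa$ and $\Theta$ are fixed. For a function $Z$ on $[t_*,1]\times\mathbb R^d$, with $t_*>0$, we consider two conditions.

**(A)** At each point $(t,x)$ there are numbers $\mathsf a\in[0,1]$ and $\mathsf k\ge0$ such that
$$|\partial_x^\gamma Z|\le C_1\mathsf a\,\mathsf k^{|\gamma|}\quad(|\gamma|\le r+1),\qquad \mathsf a\mathsf k\le t^{-1/2},\qquad t\mathsf k\le C_1\langle x\rangle.$$

**(B)** The function $Z$ is continuous and piecewise smooth in time with values in $C_c^\infty$, and $R=i\partial_tZ+\frac12\Delta Z-F(Z)$ satisfies $\|R(t)\|_t\le\eta t^K$.

**Lemma 2.4.** *There is $C_1$ such that, for all $K\ge1$ and $\eta>0$, there are functions $Z^\pm\in C([0,1];X)$ of norm at most $\eta$ with the following properties.*

*(a) $Z^+(0)=Z^-(0)$. This function is smooth outside the origin and supported in the unit ball.*

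*(b) For large $N$ there are functions $Z^{\pm,N}$ satisfying (A) and (B) on $[t_N,1]$, with $\sup_{[t_N,1]}\|Z^{\pm,N}-Z^\pm\|_X\to0$. On each compact subset of $(0,1]\times\mathbb R^d$, $Z^{\pm,N}=Z^\pm$ for $N$ large.*

*(c) There is $c>0$ such that $\|Z^+(t_n)-Z^-(t_n)\|_{L^\infty}\ge c\,\theta^{n/2}$ for large $n$.*

**Lemma 2.5.** *For every $C_1$ there are $K\ge r+1$, $\eta_0>0$ and $C$, independent of $t_*$, with the following property. Let $Z$ satisfy (A) and (B) on $[t_*,1]$ with $\eta\le\eta_0$. Then (1.2) has a solution $z\in C([t_*,1];H^\infty)$ with $z(t_*)=Z(t_*)$, and*
$$\|z(t)-Z(t)\|_t\le C\eta t^K.$$

It is essential that $C_1$ in Lemma 2.4 does not depend on $K$.

### 2.4. Proof of Theorem 1.1

Take $C_1$ from Lemma 2.4, then $K$ from Lemma 2.5, and let $\eta$ be small. We obtain smooth solutions $z^{\pm,N}=Z^{\pm,N}+w^{\pm,N}$ on $[t_N,1]$ with
$$\|w^{\pm,N}\|_t\le C\eta t^K,\qquad \|w^{\pm,N}\|_{H^r}\le C\eta t.$$

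By (1.2) and (A), the functions $z^{\pm,N}$ are locally equi-Lipschitz in time on $(0,1]\times\mathbb R^d$. The weights in $\|\cdot\|_t$ give uniform decay at infinity. By Ascoli's theorem and interpolation, a subsequence of $w^{\pm,N}$ converges to some $w^\pm$ in $C_{loc}((0,1];H^{r-1})$. The limit satisfies the same bounds, so it extends continuously by $w^\pm(0)=0$, and the convergence is uniform on $[t_N,1]$.

Set $z^\pm=Z^\pm+w^\pm$. Since $H^{r-1}\subset X\cap C^2$, these functions belong to $C([0,1];X)$, have the same initial value, and solve (1.2) classically for $t>0$. Condition (A) gives $|\nabla z^\pm|\le Ct^{-1/2}$.

The space $X$ is a Banach algebra, so inverse stereographic projection is analytic near $0$ in $X$. After renaming $\eta$, this yields maps $\mathbf m^\pm$ satisfying (i), (ii) and (iii). They are weak solutions on $[0,1]$ because $t^{-1/2}$ is integrable. If $s\ge1$, the conservation of energy passes to the limit by (iii), and extends to $t=0$ by (i).

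Finally, $\|w^\pm(t_n)\|_{L^\infty}\le C\nu^n=o(\theta^{n/2})$, so (iv) follows from Lemma 2.4(c). ∎

## 3. Proof of the main lemmas

### 3.1. Auxiliary results

**Lemma 3.1.** *Let $z$ be a smooth solution of (1.2), $h=(1+|z|^2)^{-1}$ and $\Gamma=2g(z)\nabla z$. If $W$ is smooth, decays at infinity and satisfies $i\partial_tW+\frac12\Delta W-\Gamma\cdot\nabla W=f$, then*
$$\frac d{dt}\|hW\|_{L^2}\le C\|\nabla z\|_{L^\infty}^2\|hW\|_{L^2}+\|hf\|_{L^2}.$$

*Proof.* Let $\Gamma_0=2g(z)\partial_tz$, $\mathcal D_0=\partial_t-\Gamma_0$ and $\mathcal D_k=\partial_k-\Gamma_k$. We have $\partial_th^2=-2h^2\operatorname{Re}\Gamma_0$ and $\partial_kh^2=-2h^2\operatorname{Re}\Gamma_k$. These derivatives are therefore compatible with the scalar product $h^2W_1\overline{W_2}$, and
$$i\mathcal D_0W+\tfrac12\sum_k\mathcal D_k^2W=f+\big(\tfrac12\Gamma^2-i\Gamma_0-\tfrac12\operatorname{div}\Gamma\big)W.$$
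By (1.2),
$$i\Gamma_0+\tfrac12\operatorname{div}\Gamma=2g(z)F(z)+\nabla(g(z))\cdot\nabla z=O(|\nabla z|^2).$$
Multiply by $h^2\overline W$, integrate, and take imaginary parts. ∎

**Lemma 3.2.** *Let $p\ge2$, $|\gamma_i|\le r$ and $l+\sum_i|\gamma_i|\le r+2$. Then*
$$\Big\|\langle x\rangle^l\prod_{i=1}^p(t\partial)^{\gamma_i}f_i\Big\|_{L^2}\le Ct^{-(p-1)d/2}\prod_{i=1}^p\|f_i\|_t.$$

*Proof.* Put the factor of highest order, say $f_1$, in $L^2$ with the weight of exponent $\min(l,r-|\gamma_1|)$. The remaining weight has exponent at most $2$, and the other factors have order at most $r/2+1$. Since $r=d+8$, the rescaled Sobolev inequality gives
$$\|\langle x\rangle^2(t\partial)^{\gamma}f\|_{L^\infty}\le Ct^{-d/2}\|f\|_t\qquad\text{for }|\gamma|\le r/2+1.\qquad∎$$

**Lemma 3.3.** *A product of functions supported in $\mathcal B_{j^1},\dots,\mathcal B_{j^{2p+1}}$ is supported in $\mathcal B_j$, where $j=j^1-j^2+\dots+j^{2p+1}$.*

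*Proof.* If all the first indices are equal, they equal $j_1$. Otherwise the product is supported where $x'\in\mathcal B'_0\cap\mathcal B'_1\subset\mathcal B'_{j_1}$. The same holds for the second indices. ∎

### 3.2. Study of equation (1.2)

Let us prove Lemma 2.5. The constants here depend only on $d$ and $C_1$.

Let $z$ be given by Theorem 2.1, as long as the map avoids the south pole. All the norms $\|\langle x\rangle^l\partial^\gamma z\|_{L^2}$ are finite. Indeed, the functions $\partial^\gamma z$ solve equations as in Lemma 3.1, with sources that are linear, with bounded coefficients, in derivatives of order at most $|\gamma|$. One applies that lemma with truncated weights and argues by induction on $l$.

Let $w=z-Z$ and $K\ge r+1$. We work on the maximal interval on which $\|w\|_t\le t^K$. There, $|z|\le C$ and $|\nabla z|\le Ct^{-1/2}$.

Put $\xi=\nabla Z$ and $\tilde g=g(z)-g(Z)$. Since $g(0)=0$, condition (A) gives, for $|\gamma|\le r$,
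$$|(t\partial)^\gamma Z|+|(t\partial)^\gamma g(Z)|+t^{1/2}|(t\partial)^\gamma\xi|\le C\langle x\rangle^{|\gamma|}.\tag{3.1}$$
For $\gamma\ne0$ it also gives
$$|(t\partial)^\gamma(g(Z)\xi)|\le C\,t\mathsf a^2\mathsf k^2\,(t\mathsf k)^{|\gamma|-1}\le C\langle x\rangle^{|\gamma|-1}.\tag{3.2}$$
Writing $\tilde g=\int_0^1dg(Z+\sigma w)w\,d\sigma$ and using (3.1) and Lemma 3.2, we get $\|\tilde g\|_t\le C\|w\|_t$.

The equation for $w$ is
$$i\partial_tw+\tfrac12\Delta w=\tilde g\,\xi^2+2g(Z)\,\xi\cdot\nabla w+2\tilde g\,\xi\cdot\nabla w+g(z)(\nabla w)^2-R.$$
Apply $\mathsf Z=\langle x\rangle^l(t\partial)^\gamma$, where $l+|\gamma|\le r$, and set $W=\mathsf Zw$. The terms in which all the derivatives fall on one factor $\nabla w$ add up to $\Gamma\cdot\mathsf Z\nabla w$. (For $\gamma=0$ there is an extra term $-\langle x\rangle^lg(z)(\nabla w)^2$, which belongs to the last group below.) The other terms are estimated in $L^2$ as follows.

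- The commutators of $\mathsf Z$ with $\partial_t$ and $\Delta$, and the difference $\Gamma\cdot\mathsf Z\nabla w-\Gamma\cdot\nabla W$, are bounded by $Ct^{-1}\|w\|_t$.
- By (3.1), $\|\mathsf Z(\tilde g\,\xi^2)\|_{L^2}\le Ct^{-1}\|w\|_t$.
- The remaining terms coming from $g(Z)\xi\cdot\nabla w$ have at least one derivative on $g(Z)\xi$. By (3.2), they are bounded by $Ct^{-1}\|w\|_t$.
- All other terms, except $\mathsf ZR$, contain two or three factors among $w$ and $\tilde g$. By (3.1), each is bounded by $Ct^{-2}$ times a product as in Lemma 3.2. Their norms are at most $Ct^{-d-2}\|w\|_t^2\le C\|w\|_t$.

The quantity $\mathcal E=\sum_{l,\gamma}\|hW\|_{L^2}$ is equivalent to $\|w\|_t$. Lemma 3.1 yields
$$\mathcal E'\le\frac{C_2}t\,\mathcal E+C\eta t^K,\qquad\mathcal E(t_*)=0,$$
where $C_2$ does not depend on $K$. Choose $K=\max(C_2,r+1)$. Gronwall's lemma gives $\mathcal E(t)\le C\eta t^{K+1}$.

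For small $\eta$ this improves the assumed bound. It also keeps $z$ bounded in $H^r$. By Theorem 2.1, the solution reaches $t=1$. ∎

### 3.3. Study of the transfer map

Let us prove Lemma 2.3. In this subsection, $C$ is independent of $\kappa$ and $\Theta$.

In the variables $\tau=(t-1)/\delta\in[-\Lambda,\Lambda]$ and $Y=(x-\mathbf e)/\delta$, system (2.4) reads
$$(\partial_\tau+v_j\cdot\nabla_Y+\beta_j)A_j=i\chi N_j(A),\qquad v_j=V_j+\delta H_j(Y-V_j\tau).\tag{3.3}$$
Here $H_j(\tau)$ is a bounded positive diagonal matrix and $\beta_j=\frac\delta2\operatorname{tr}H_j$.

Since $\Lambda\chi\to0$ as $\Theta\to\infty$, Picard iteration along the rays gives a smooth solution, which depends continuously on $B$ in the $C^\infty$ topology. By Lemma 3.3, $A_j$ is supported in $\mathcal B_j$. On these sets $v_j=V_j+O_\kappa(\delta)$. Uniformly for $|B|\le2$,
$$A_j=\sigma_j\rho(Y-V_j\tau)+O_\kappa(\chi)\quad(j\ne11),\qquad A_{11}=\varsigma B(\omega^{-1}y_1)+O_\kappa(\chi).\tag{3.4}$$
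In particular $\mathcal TB\in\mathcal F$ and $|\mathcal TB|\le2$.

Since $v_{10}\cdot v_{01}=v_{00}\cdot v_{11}$, we have
$$N_{00}=\Big(|v_{00}|^2|A_{00}|^2+2\sum_{j\ne00}v_{00}\cdot v_j\,|A_j|^2\Big)A_{00}+2\,v_{00}\cdot v_{11}\,A_{10}A_{01}\bar A_{11}.\tag{3.5}$$
We shall also use $|V_0|=\kappa|V_1|$ and $V_0\cdot V_1=-\frac\kappa2|V_1|^2$.

**Step 1: two invariant sets.** Define the convex sets
$$\mathcal K^\pm=\big\{B\in\mathcal F:\ |B|\le2,\ \ |\operatorname{Im}B(y)\mp1|\le0.1\text{ for }|y|\le\sqrt\kappa\big\}.$$
Let $B\in\mathcal K^\pm$, and follow a ray of $S_{00}$ with label $|y|\le\sqrt\kappa$. Along it, $Y=V_0\tau+D_0y$. By (3.5),
$$\frac d{d\tau}\big(D_0^d|A_{00}|^2\big)=-4\chi D_0^d\,(v_{00}\cdot v_{11})\operatorname{Im}\big(\bar A_{00}A_{10}A_{01}\bar A_{11}\big).$$
Put
$$k(y,\tau)=\rho\big(y+(V_0-V_{10})\tau\big)\,\rho\big(y+(V_0-V_{01})\tau\big).$$
By (3.4), $\bar A_{00}A_{10}A_{01}=-k+O_\kappa(\chi)$. Integrating, we find
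$$|b(y)|^2=1+2\chi\kappa\varsigma|V_1|^2\int k(y,\tau)\operatorname{Im}B(\omega^{-1}y_1)\,d\tau+O_\kappa(\chi^2+\delta).$$
Also $b(y)=e^{-i\varphi}+O_\kappa(\chi)$.

We insert these two formulas in (2.7). Since $\Theta\chi\kappa^3\varsigma=G$ and $\Theta(\chi^2+\delta)=O_\kappa(1/\Theta)$, we obtain
$$\mathcal TB(y)=\exp\Big(2iI|V_1|^4G\int k(y,\tau)\operatorname{Im}B(\omega^{-1}y_1)\,d\tau\Big)+O_\kappa(1/\Theta).$$

Where $k\ne0$, we have $|\tau|\le C$, hence $|y_1|\le C\kappa\le\sqrt\kappa$. Thus $\pm\operatorname{Im}B\in[0.9,1.1]$ in the integral.

Let $\Theta\to\infty$ and then $\kappa\to0$. Then $I\to\frac2{d-1}$, $|V_1|^4\to4$ and $\int k\,d\tau\to k_0$, uniformly for $|y|\le\sqrt\kappa$. By the choice of $G$, the quantity $2I|V_1|^4G\int k\,d\tau$ tends to $\pi/2$. The argument of the exponential therefore lies in $\pm\frac\pi2[0.85,1.15]$, where the sine has modulus larger than $0.97$. Hence $\mathcal T(\mathcal K^\pm)\subset\mathcal K^\pm$.

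**Step 2: a linear estimate.** Consider
$$(\partial_\tau+v_j\cdot\nabla_Y+\tilde\beta_j)\zeta_j=i\chi\,dN_j(A)\zeta,\tag{3.6}$$
with arbitrary coefficients $\tilde\beta_j(\tau)\ge0$. Assume that initially $|\zeta_{11}|\le E$ and the other components vanish.

Integration along the rays gives $|\zeta_{11}|\le2E$, and $|\zeta_j|\le C_\kappa\chi E$ for $j\neq11$. By (3.5), the derivative of $N_{00}$ with respect to $(A_{11},\bar A_{11})$ is bounded by $C\kappa(|A_{10}A_{01}|+|A_{11}|)$. Along a ray of $S_{00}$, (3.4) gives
$$\int\big(|A_{10}A_{01}|+|A_{11}|\big)\,d\tau\le C+C\varsigma/\kappa+C_\kappa\chi\le C.$$
Hence, for $\Theta$ large,
$$|\zeta_{00}|\le C\chi\kappa E+C_\kappa\chi^2E\le C\chi\kappa E.\tag{3.7}$$
Additional data or source terms contribute a constant, depending on $\kappa$ and $\Theta$, times their sup norms. All these constants are independent of the $\tilde\beta_j$.

The derivative of (2.7) with respect to $b$ is at most $C\Theta\kappa^2$. Taking $E=2\varsigma\|f\|_{L^\infty}$ in (3.7), we get
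$$\|\mathcal T'(B)f\|_{L^\infty}\le C\,\Theta\chi\kappa^3\varsigma\,\|f\|_{L^\infty}\le C_0\|f\|_{L^\infty},\tag{3.8}$$
where $C_0$ is independent of $\kappa$ and $\Theta$.

**Step 3: tame estimates.** Let $|f|_p$ be the supremum of the operator norm of the $p$-th differential of $f$, and let $|\gamma|=p\ge1$.

Apply $\partial_Y^\gamma$ to (3.3). Since $H_j$ is diagonal and positive, $\partial^\gamma A$ solves (3.6) with
$$\tilde\beta_j=\beta_j+\delta\sum_i\gamma_i(H_j)_{ii}\ge0,$$
and with a source involving only derivatives of order less than $p$. By induction, this source is bounded in terms of $\|B\|_{C^{p-1}}$.

Since $D_1(t^-)\ge1/(3\kappa)$, we can take $E=2\varsigma(3\kappa)^p|B|_p$. Returning from $\partial_Y^\gamma A_{00}$ to $|b|_p$ costs a factor $C(2\sqrt d)^p$. Enlarging $C_0$, independently of $p$, we obtain
$$|\mathcal TB|_p\le C_0(6\sqrt d\,\kappa)^p|B|_p+\Phi_p(\|B\|_{C^{p-1}}),\tag{3.9}$$
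with $\Phi_p$ nondecreasing. The same argument applied to the linearized system gives
$$|\mathcal T'(B)f|_p\le C_0(6\sqrt d\,\kappa)^p|f|_p+C_{p,B}\|f\|_{C^{p-1}}.\tag{3.10}$$
We take $\kappa$ so small that $C_0\theta\le\frac12$ and $C_0(6\sqrt d\,\kappa)^p\le\frac12$ for all $p\ge1$.

**Step 4: conclusion.** By (3.9), we can choose numbers $R_p$ inductively so that
$$\{B\in\mathcal K^\pm:\ |B|_p\le R_p\text{ for all }p\ge1\}$$
contains $\pm i\rho$ and is invariant under $\mathcal T$. This set is convex and compact in $C^\infty$. The Schauder–Tychonoff theorem provides the fixed point $B_0^\pm$.

The iteration $B\mapsto\theta^k\mathcal T'(B_0^\pm)B+f$ converges uniformly by (3.8). By (3.10) and induction on $p$, it stays bounded in every $C^p$. Its limit is the required solution. ∎

### 3.4. The consistency estimates

Let us prove Lemma 2.4. We fix a sign and omit it. We first construct a formal solution of (1.3),
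$$u=\sum_jA_je^{iS_j/\varepsilon},\qquad A_j=\sum_{k\ge0}\varepsilon^kA_{j,k},\qquad \operatorname{supp}A_{j,k}\subset\mathcal B_j.$$
The beam $11$ is present only for $t\ge t^-$.

**Step 1: outside the crossing.** By Lemma 2.2, for $t\notin(t^-,t^+)$ only the modes $j\in\square$ occur, and their supports are disjoint. Each of them must solve (1.4).

Use the variable $y=(y'_{j_1},y''_{j_2})$ and write $A_j=J^{-1/2}b$, with $J=D_{j_1}D_{j_2}^{d-1}$. Then (1.4) becomes
$$i\partial_tb+\frac\varepsilon2\Delta_xb=\frac\Theta J\,\frac{\bar b\,(iv_jb+\varepsilon\nabla_xb)^2}{1+\Theta\varepsilon|b|^2/J}.\tag{3.11}$$
Here $\partial_t$ is taken at fixed $y$, the velocity $v_j$ depends only on $y$, and $\nabla_x$ equals $\nabla_y$ times a diagonal matrix of size $O((1+t)^{-1})$.

The leading term solves
$$\partial_tb_0=i\Theta J^{-1}|v_j|^2|b_0|^2b_0,$$
so it keeps its modulus and is explicit. Each $b_k$, $k\ge1$, solves a linear differential equation in $t$ whose coefficients and source are $O((1+t)^{-2})$, together with their $y$-derivatives. Thus all the $b_k$ have a fixed support in $y$, and are bounded with all their derivatives uniformly in time.

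On $[0,t^-]$, for $j\ne11$, we prescribe the leading term by (2.5) at $t=t^-$, and we impose $b_k(0)=0$ for $k\ge1$. These three beams do not depend on the sign.

**Step 2: the crossing.** On $[t^-,t^+]$ the equations are
$$i\mathcal L_jA_j+\frac\varepsilon2\Delta A_j-\frac{q_j}\varepsilon A_j=\Theta\,\mathcal N_j,\qquad j\in\mathbb Z^2.\tag{3.12}$$
Here $\mathcal N_j$ collects the monomials of the expanded nonlinearity whose alternating sum of indices is $j$. This is legitimate because $S_j$ is affine in $j$. By (2.3), $q_j\ge\frac14$ on $\mathcal B_j$ when $j\notin\square$.

At order zero we set $A_{j,0}=0$ for $j\notin\square$, and we are left with (2.4).

At order $k\ge1$, equation (3.12) first gives $A_{j,k}$ for $j\notin\square$, by division by $q_j$, in terms of lower orders. The four coefficients with $j\in\square$ then solve the linearization of (2.4), with a source determined by lower orders.

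Only finitely many modes occur at each order, and Lemma 3.3 gives the support property. The data at $t^-$ for $j\ne11$ come from Step 1. For $j=11$ they are given by (2.6), with $B$ replaced by a series $\sum_k(\theta\varepsilon)^kB_k$. After $t^+$, the four beams are continued by (3.11).

**Step 3: matching.** For the beam $00$ we have $J=D_0^d$ and $v_{00}=V_0+\frac\delta2y$. The flow of the leading equation from $t^+$ to $t^-/\nu$ is thus exactly (2.7). Consequently, the profile $b$ of this beam at time $t^-/\nu$ is
$$\mathcal TB_0+\sum_{k\ge1}\varepsilon^k\big(\theta^k\mathcal T'(B_0)B_k+f_k\big),$$
where $f_k\in\mathcal F$ depends only on $B_0,\dots,B_{k-1}$. By Lemma 2.3, we can take $B_0=B_0^\pm$ and choose the $B_k$ successively so that this series equals $\sum_k\varepsilon^kB_k$.

**Step 4: truncation.** Truncate all the series after the order $M$. The residual in (3.11) and (3.12) is then $O(\varepsilon^M)$, with all its derivatives.

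We also need it to be small near $t=0$. For $j\ne11$, let $\hat b$ be the Taylor polynomial of degree $M$ in $t$ that (3.11) assigns to the datum $b_0(0,\cdot)$. Its coefficients are smooth in $(\varepsilon,y)$ and supported in the support of the datum.

The $b_k$ solve (3.11) order by order. Hence $\hat b$ differs by $O(\varepsilon^{M+1})$ from the Taylor polynomial of $\sum_{k\le M}\varepsilon^kb_k$. We add this difference to the beam, multiplied by a cutoff in $t$ which equals $1$ near $0$ and vanishes for $t\ge\frac12$.

The values at $t=0$ and $t=t^-$ are unchanged. The residual remains $O(\varepsilon^M)$ with all its derivatives, and now vanishes to order $M$ at $t=0$.

Call the result $u^\varepsilon$, and its residual in (1.3) $R^\varepsilon$. For $\varepsilon\le\varepsilon(M)$ and $|\gamma|\le r+1$,
$$|\partial_x^\gamma u^\varepsilon|\le C\varepsilon^{-|\gamma|}(1+t)^{-d/2},\qquad|\partial_x^\gamma R^\varepsilon|\le C_M\,\varepsilon^{M-|\gamma|}\min(1,t)^M.\tag{3.13}$$
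The first constant is independent of $M$: for $\varepsilon(M)$ small enough, it is determined by the leading terms.

**Step 5: summation over the scales.** For $n\ge n_0$, let
$$z_n(t,x)=\sqrt{\Theta\varepsilon_n}\;u^{\varepsilon_n}\big(t/\nu^n,\ \omega^{-n}x/\mu^n\big).$$
If $n>n_0$, we remove the beam $00$ from $z_n$ for $t\ge t_{n-1}$. By (2.2), (2.6) and Step 3, at that time it coincides exactly with the beam $11$ which appears in $z_{n-1}$. Set
$$Z=\sum_{n\ge n_0}z_n\ \text{ on }[0,1],\qquad Z^N=\sum_{n_0\le n\le N}z_n\ \text{ on }[t_N,1].$$
Then $Z^N$ is continuous in time. By Lemma 2.2, the $z_n$ have disjoint supports, so the residual of $Z^N$ is the sum of their residuals $R_n$.

Since $\varepsilon_n\mu^n=\kappa^n$, estimate (3.13) gives
$$|\partial^\gamma z_n|\le C\mathsf a\,\mathsf k^{|\gamma|},\qquad\mathsf a=\theta^{n/2}(1+t/\nu^n)^{-d/2},\qquad\mathsf k=\kappa^{-n}.\tag{3.14}$$
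We have $\mathsf a\mathsf k=\nu^{-n/2}(1+t/\nu^n)^{-d/2}\le t^{-1/2}$.

None of the velocities $V_j$ vanishes, and the tubes are narrow. Hence, on the support of $z_n$ and for $t\le1$,
$$c\,t\kappa^{-n}\le\langle x\rangle\le C\kappa^{-n}.\tag{3.15}$$
This proves (A), with $C_1$ independent of $M$ and $n_0$. It also shows that the sum is locally finite for $t>0$.

Next, $\theta=\nu^{c_0}$ with $c_0=\frac{1-\lambda}{1+\lambda}$, and $\kappa\ge\nu$. By (3.13) and (3.15),
$$\|R_n(t)\|_t\le C_M\,\nu^{n(c_0M-r-d-1)}\min(1,t/\nu^n)^M.$$
Choose $M$ with $c_0M\ge K+r+d+2$. The right-hand side is then at most $C_M\nu^nt^K$, and (B) follows for $n_0$ large.

The support of $z_n(t)$ has measure at most $C\mu^{nd}(1+t/\nu^n)^d$. By (3.14) and interpolation,
$$\|z_n(t)\|_{H^s}\le C\kappa^{n(\frac{1+(d-1)\lambda}2-s)},\qquad\|z_n(t)\|_{C^\alpha}\le C\kappa^{n(\frac{1-\lambda}2-\alpha)}.$$
Both exponents are positive by (2.1). The series therefore converges in $X$ uniformly in time, and its sum is small for $n_0$ large. When it is regrouped by beams, its terms are continuous in time. This gives $Z\in C([0,1];X)$ and (b).

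At $t=0$, the function $z_n$ is smooth, independent of the sign, and supported in $\{|x|\le C\mu^n\}$. This gives (a).

Finally, at time $t_n$ and at the point $\ell_{11}^n(t_n)$, only the incoming carrier is nonzero. By (2.6), at this point
$$|Z^+-Z^-|=\sqrt{\Theta\theta^{n+1}}\,D_0(t^-/\nu)^{-d/2}\,\big|B_0^+(0)-B_0^-(0)+O(\theta^n)\big|.$$
Since $|B_0^+(0)-B_0^-(0)|\ge1.8$, we obtain (c). ∎

## Appendix A. Proof of Lemma 2.2

By scaling, it suffices to compare a line $\ell_j$, $j\neq11$, with the lines of scale $n\ge0$. All the lines lie in the plane $\mathbb C$.

Write $\omega\mathbf e=a+ib$, so that $a=-\frac{1+\sqrt3}2$ and $b=\frac{\sqrt3-1}2$. Let $p_j=\ell_j(0)=\mathbf e-V_j$. Up to errors $O(\kappa)=o(\mu)$,
$$V_{00}=0,\qquad V_{10}=1-\mu a,\qquad V_{01}=i(1-\mu b),\qquad V_{11}=V_{10}+V_{01},$$
$$p_{00}=1+i,\qquad p_{10}=\mu a+i,\qquad p_{01}=1+i\mu b.$$

**The four lines of a crossing.** The lines $\ell_j$, $j\in\square$, meet at $t=1$. Their mutual distances are at least $|t-1|/2$, and so are $|\ell_1'-\ell_0'|$ and $|\ell_1''-\ell_0''|$. The radii of the corresponding tubes and balls are at most $C_\kappa\delta(1+t)$. For $\Lambda$ large depending on $\kappa$, and $\delta$ small, these sets are therefore disjoint when $|t-1|\ge\Lambda\delta$.

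**The other pairs.** Any other line $\ell^n_{j'}$ has velocity $(\omega/\kappa)^qW$, where $W\in\{V_{11},V_{10},V_{01}\}$, $q\in\{n-1,n\}$ and $q\ge1$. Thus
$$\ell^n_{j'}(t)-\ell_j(t)=P+\kappa^{-q}t\,U,\qquad P=-p_j+O(\mu^q),\qquad U=\omega^qW+O(\kappa).$$
We claim that $|P\wedge U|\ge c\mu$, uniformly in $q$, where $P\wedge U=\operatorname{Im}(\bar PU)$.

As $\kappa\to0$, the arguments of $p_j$ and $W$ tend to elements of $\{0,\frac\pi4,\frac\pi2\}$. The limiting vectors $p_j$ and $\omega^qW$ are parallel only if $3$ divides $q$ and $(p_j,W)$ is one of the three pairs below. In all other cases the claim is immediate.

In the three exceptional cases $q\ge3$, so the errors in $P$ and $U$ are $o(\mu)$. Moreover,
$$p_{00}\wedge V_{11}=\mu(a-b)+o(\mu),$$
$$p_{10}\wedge V_{01}=\mu a+o(\mu),\qquad p_{01}\wedge V_{10}=-\mu b+o(\mu).$$
Since $a$, $b$ and $a-b$ are nonzero, the claim follows.

The vectors $P$ and $U$ are bounded, so
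$$|P+\kappa^{-q}tU|\ge c\mu(1+\kappa^{-q}t)\qquad\text{for all }t\ge0.$$
The sum of the radii of the two tubes is at most $C_\kappa\delta(1+\kappa^{-q}t)$. They are disjoint for $\delta$ small, uniformly in $n$. ∎

## References

1. D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).
2. F. Alouges, A. Soyeur, *On global weak solutions for Landau–Lifshitz equations: existence and nonuniqueness*, Nonlinear Anal. 18 (1992).
3. I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, *Global Schrödinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces*, Ann. of Math. 173 (2011).
4. C. Besse, R. Carles, F. Méhats, *An asymptotic preserving scheme based on a new formulation for NLS in the semiclassical limit*, Multiscale Model. Simul. 11 (2013).
5. R. Carles, E. Dumas, C. Sparber, *Multiphase weakly nonlinear geometric optics for Schrödinger equations*, SIAM J. Math. Anal. 42 (2010).
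6. R. Carles, L. Gassot, *Pathological set with loss of regularity for nonlinear Schrödinger equations*, Ann. Inst. H. Poincaré C 42 (2025).
7. P. Chartier, L. Le Treust, F. Méhats, *Uniformly accurate time-splitting methods for the semiclassical linear Schrödinger equation*, arXiv:1601.04825.
8. M. Christ, *Nonuniqueness of weak solutions of the nonlinear Schrödinger equation*, arXiv:math/0503366.
9. M. Christ, J. Colliander, T. Tao, *Ill-posedness for nonlinear Schrödinger and wave equations*, arXiv:math/0311048.
10. M. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data*, preprint (2025).
11. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).
12. J.-M. Coron, *Nonuniqueness for the heat flow of harmonic maps*, Ann. Inst. H. Poincaré C 7 (1990).
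13. P. Germain, T.-E. Ghoul, H. Miura, *On uniqueness for the harmonic map heat flow in supercritical dimensions*, Comm. Pure Appl. Math. 70 (2017).
14. E. Grenier, *Semiclassical limit of the nonlinear Schrödinger equation in small time*, Proc. Amer. Math. Soc. 126 (1998).
15. R. Jerrard, D. Smets, *On Schrödinger maps from $T^1$ to $S^2$*, Ann. Sci. Éc. Norm. Supér. 45 (2012).
16. H. Jia, V. Šverák, *Are the incompressible 3d Navier–Stokes equations locally ill-posed in the natural energy space?*, J. Funct. Anal. 268 (2015).
17. J.-L. Joly, G. Métivier, J. Rauch, *Coherent and focusing multidimensional nonlinear geometric optics*, Ann. Sci. Éc. Norm. Supér. 28 (1995).
18. H. McGahagan, *An approximation scheme for Schrödinger maps*, Comm. Partial Differential Equations 32 (2007).
19. F. Merle, *Construction of solutions with exactly $k$ blow-up points for the Schrödinger equation with critical nonlinearity*, Comm. Math. Phys. 129 (1990).
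20. P.-L. Sulem, C. Sulem, C. Bardos, *On the continuous limit for a system of classical spins*, Comm. Math. Phys. 107 (1986).
21. K. Widmayer, *Non-uniqueness of weak solutions to the wave map problem*, Ann. Inst. H. Poincaré C 32 (2015).
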